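\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\bs}{\mathbf s}
\newcommand{\TT}{\mathbb T}
\newcommand{\Lb}{\bar\Lambda}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\eul}{eul}
\DeclareMathOperator{\BSD}{BSD}
\DeclareMathOperator{\SL}{SL}
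\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Dihedral twists of the Eisenstein quotient]{Special values of $L$-functions for dihedral twists of the Eisenstein quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N,p\geq5$ be primes with $p\mid N-1$. We prove the $p$-Eisenstein part of the Birch and Swinnerton-Dyer formula for the central $L$-value of $J_0(N)$ twisted by any ring class character of any imaginary quadratic field, whenever the sign of the functional equation is $+1$. For genus characters, this turns the modulo $p$ theorems of Mazur and of Lecouturier--Wang on quadratic twists into equalities of valuations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

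\section{Introduction}

Fix primes $N,p\geq5$ with $p\mid N-1$. By the work of Mazur \cite{Ma77}, the Eisenstein ideal $I$ and $p$ generate a maximal ideal $\fP$ of the Hecke algebra of $S_2(\Gamma_0(N))$. We write $\TT$ for the $\fP$-adic completion of this algebra, and $H^\pm$ for that of $H_1(X_0(N),\Z)^\pm$. In \cite{Ma79}, Mazur verified the Birch and Swinnerton-Dyer (BSD) conjecture ``modulo $\fP$'' for odd quadratic twists of $J_0(N)$, or equivalently of its $p$-Eisenstein quotient. Even twists were treated by Lecouturier and Wang.

\begin{thm}[\cite{LW}]\label{thm:LW}
Suppose $p^2\nmid N-1$. Let $D>1$ be a fundamental discriminant prime to $p$ with $\chi_D(N)=1$. The modular symbol $\sum_{a\bmod D}\chi_D(a)\{0,a/D\}$ lies in $IH^+$. It lies in $I^2H^+$ exactly when the $\fP$-primary Selmer group of the twist of $J_0(N)$ by $\chi_D$ is non-zero.
\end{thm}

The BSD conjecture predicts more, namely the exact valuation of the $L$-value. We prove this prediction for a larger family of twists, most of which are non-abelian.

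Let $f=\sum a_nq^n$ be a newform attached to $\fP$. We view it as a homomorphism $\TT\to\cO$, where $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$. Let $\ord$ be the normalized valuation of $\cO$, let $\lg$ denote length, and let $\eta\in\cO$ generate $f(I)\cO$. Put
$$T=\mathrm{Ta}_\fP(J_0(N))\otimes_\TT\cO,\qquad W=T\otimes\Q_p/\Z_p .$$
A subscript denotes a twist, and $\Sel$ is the Bloch--Kato Selmer group. Let $\Omega_f^\pm$ be the integrals of $2\pi if(z)dz$ along integral cycles generating $H^\pm$ over $\TT$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $K$ be an imaginary quadratic field of discriminant $D_K$, and let $\psi$ be a ring class character of $K$ of conductor $c(\psi)$. Suppose that $K$ has a single prime $\fN$ above $N$ and that $\psi$ is trivial on its decomposition group. Then $L(f/K,\psi,1)\neq0$ if and only if $\Sel(K,W_\psi)$ is finite. In that case
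$$\ord\left(\frac{c(\psi)\sqrt{D_K}\,L(f/K,\psi,1)}{\Omega_f^+\Omega_f^-}\right)=\lg\Sel(K,W_\psi)-2\lg H^0(K,W_\psi)+\sum_vt_v(\psi).$$
\end{thm}

By the Tunnell--Saito theorem, the hypothesis says precisely that $L(f/K,\psi,s)$ has sign $+1$. Nothing else is assumed. The prime $p$ may be split, inert or ramified in $K$, and any power of $p$ may divide $N-1$, the class number, $c(\psi)$ or the order of $\psi$.

The local terms $t_v$ are defined in section \ref{sec:local}. For $v\nmid p$ they are the usual Tamagawa exponents. One has $t_\fN=\ord\eta$, and for $v\ne\fN$ the term $t_v$ vanishes unless $\psi$ maps the inertia group at $v$ onto a non-trivial $p$-group. Multiplying over characters gives the BSD formula in its familiar shape.

\begin{cor}\label{cor:fields}
Suppose $N$ does not split in $K$. Let $H/K$ be a subextension of degree $d$ of a ring class field, in which $\fN$ splits completely. Then $L(f/H,1)\ne0$ if and only if $\Sel(H,W)$ is finite. In that case
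$$\ord\left(\frac{\sqrt{D_H}\,L(f/H,1)}{(\Omega_f^+\Omega_f^-)^d}\right)=\lg\Sel(H,W)-2\lg H^0(H,W)+d\ord\eta .$$
\end{cor}

Genus characters give back the quadratic twists.

\begin{cor}\label{cor:quad}
Let $D\neq1$ be a fundamental discriminant of sign $\pm$. Suppose $\chi_D(N)=1$ if $D>0$, and $\chi_D(N)\ne1$ if $D<0$. Then, as elements of $\Z\cup\{\infty\}$,
$$\ord\left(\frac{\sqrt D\,L(f,\chi_D,1)}{\Omega_f^\pm}\right)=\lg\Sel(\Q,W_{\chi_D})+\begin{cases}\ord\eta&\text{if }D>0,\\0&\text{if }D<0.\end{cases}$$
\end{cor}

If $p^2\nmid N-1$, then $\TT$ is a discrete valuation ring with maximal ideal $I\TT$, and one may take $\cO=\TT$. The corollary then says that the modular symbol of Theorem \ref{thm:LW} generates $I^{1+s}H^+$, where $s$ is the length of the Selmer group.

The proof takes place over the Iwasawa algebra $\Lambda=\cO[[X]]$ of the anticyclotomic $\Z_p$-extension of $K$. We compare a theta element $\theta\in\Lambda$ with the characteristic element $\mathcal A$ of a Selmer complex, in three steps.
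\begin{itemize}
\item Step 1 (the $L$-value). The reduction of $\theta$ is the discrete logarithm modulo $\fN$ of a system of elliptic units, and it is non-zero. For some $\psi$ the natural theta element has positive $\mu$-invariant. One must then divide it by a Tamagawa factor, and the elliptic units get replaced by combinations of their Kolyvagin derivatives.
\item Step 2 (the Selmer group). The main conjecture for $K$ shows that $\mathcal A$ has the same Iwasawa invariants as $\theta^2$.
\item Step 3 (a divisibility). An Euler system argument with bounded error terms shows that $\theta^2/\mathcal A$ has no pole in the open unit disc. By Step 2 it is then a unit.
\end{itemize}

We now discuss earlier work. Combining one divisibility with an Eisenstein congruence is the method of Greenberg and Vatsal \cite{GV}. It was carried over to the anticyclotomic setting by Castella, Grossi, Lee and Skinner \cite{CGLS}, and developed in \cite{CGS,KY,Yin}. These papers use a field $K$ in which $p$ and the primes of the level split, and they obtain BSD formulas over $\Q$. They overlap with Corollary \ref{cor:quad}. So does the preprint \cite{OAI}, which gives the full BSD formula for elliptic curves over $\Q$ of Selmer corank at most one. To our knowledge, Theorem \ref{thm:main} is new for $\psi^2\neq1$, even for $X_0(11)$ and $p=5$. Lecouturier and Maire \cite{LM} study how often the Selmer group in Theorem \ref{thm:LW} vanishes.

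The link between the supersingular module and elliptic units in Step 1 comes from \cite{Le,DHRV}, and the non-vanishing argument follows Vatsal \cite{Va}. The Euler system in Step 3 is that of Bertolini and Darmon \cite{BD}, organized as in Howard \cite{Ho}. From Nekov\'a\v r \cite{Ne12} we take the idea of replacing multiplicity one by the argument of \cite{BLR}, at the cost of a bounded error. Bipartite Euler systems without residual irreducibility are also considered in \cite{AK}. We prove nothing about derivatives when the sign is $-1$, about $p\leq3$, or about irreducible even dihedral twists.

Sections \ref{sec:periods} and \ref{sec:CM} express the $L$-value through CM points. Step 1 occupies sections \ref{sec:cong} and \ref{sec:nonvan}, Step 2 sections \ref{sec:local} and \ref{sec:selmer}, and Step 3 section \ref{sec:ES}. The results above are deduced in section \ref{sec:end}.

\section{Notation}

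We fix embeddings of $\overline\Q$ into $\mathbf C$ and $\overline\Q_p$, and write $\tau$ for complex conjugation. Let $\varpi$ be a uniformizer of $\cO$ and $\F$ its residue field. A bar denotes reduction modulo $\varpi$, and $x\sim y$ means equality up to a $p$-adic unit. We enlarge $\cO$ when convenient.

We use the following results of \cite{Ma77} (II.11.9, II.16.3--16.6, II.18.3, II.18.10 and the Appendix).
\begin{enumerate}
\item[(M1)] $\TT$ is Gorenstein, and $I\TT$ is generated by $T_\ell-\ell-1$ for a suitable prime $\ell\nmid Np$. The modules $H^\pm$ are free of rank one, so $T$ is free of rank two.
\item[(M2)] The $\fP$-part of $J_0(N)[I]$ is the direct sum of the cuspidal and Shimura subgroups, so $T/\eta T\simeq\cO/\eta\oplus(\cO/\eta)(1)$. The $\fP$-part of the component group at $N$ is $\TT/I$, and the Shimura summand maps isomorphically onto it.
\item[(M3)] The map $t\mapsto t\{0,\infty\}$ is an isomorphism $I\TT\to H^+$.
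\end{enumerate}
Since $\bar a_p=1$, there is a $G_{\Q_p}$-stable line $T^+\subset T$ such that $T^-=T/T^+$ is unramified. Frobenius acts on $T^-$ by the unit root $\alpha$ of $x^2-a_px+p$. We have $\bar\alpha=1$ and $\bar T^+=\F(1)$.

Let $K$ and $\psi$ be as in Theorem \ref{thm:main}, and let $c$ be the prime-to-$p$ part of $c(\psi)$. Put $\fo_m=\Z+m\cO_K$ and let $K[m]$ be its ring class field. As $p\geq5$, no $K[m]$ contains $\mu_p$. Let $\Psi:G_K\to\Lambda^\times$ be the product of $\psi$ and the tautological character. Conjugation by $\tau$ inverts $\Psi$. For $v\mid p$ we put $\alpha_v=\alpha^{\deg v}$, and $\psi(v)=0$ if $\psi$ is ramified at $v$.

Let $Q$ be the set of primes $q\mid c$ which are inert in $K$ and at which $\bar\psi$ is unramified. Put $c_1=c/\prod_{q\in Q}q$. If $q\in Q$, then $q^2\nmid c$ and $p\mid q+1$. The decomposition group of $q$ in $K[cp^\infty]/K$ is $G_q=\Gal(K[cp^\infty]/K[cp^\infty/q])$, which is cyclic of order $q+1$. Fix a generator $\sigma_q$, lifted to the inertia group, and a Frobenius $\Fr_q\in G_{K_q}$ which is trivial on $K[cp^\infty]$. Then $\zeta_q=\psi(\sigma_q)\ne1$ has $p$-power order. Set
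$$m_q=\min(\ord a_q,\ord(\zeta_q-1)),\qquad \bs_\psi=\big(\varpi^{-m_q}(a_q,\zeta_q-1)\bmod\varpi\big)_{q\in Q}.$$
Thus $\bs_\psi$ is a family of non-zero vectors in $\F^2$.

\section{Periods}\label{sec:periods}

Let $S$ be the set of supersingular elliptic curves over $\overline\F_N$. The $\TT$-module $\Z[S]^0_\fP$ is free of rank one, by (M1) and \cite[Theorem 0.5]{Em}. Fix a generator $e\in\Z[S]^0$. Let $\phi:\Z[S]\to\cO[1/p]$ be the linear form with the Hecke eigenvalues of $f$ such that $\phi(e)=1$. It is integral on $\Z[S]^0$, and $\eta\phi$ is integral on $\Z[S]$. Put $\langle\phi,\phi\rangle=\sum_{E\in S}2\phi(E)^2/\#\mathrm{Aut}(E)$, and let $(f,f)$ be the Petersson norm.

\begin{prop}\label{prop:periods}
We have $8\pi^2(f,f)/\langle\phi,\phi\rangle\sim\eta\,\Omega_f^+\Omega_f^-$.
\end{prop}
\begin{proof}
Let $\gamma^\pm$ be the chosen generators of $H^\pm$. The intersection pairing is perfect, so $t\mapsto(t\gamma^+)\cdot\gamma^-$ generates $\Hom(\TT,\Z_p)$. The cokernel of the monodromy pairing on $\Z[S]^0$ is the component group. Hence $t\mapsto\langle te,e\rangle$ generates $I\Hom(\TT,\Z_p)$, by (M2). Evaluate both forms on the idempotent of $f$. The first gives $\Omega_f^+\Omega_f^-/8\pi^2(f,f)$ up to a unit, by Riemann's bilinear relations. The second gives $1/\langle\phi,\phi\rangle$.
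\end{proof}

\section{$L$-values and CM points}\label{sec:CM}

For $m$ prime to $N$, let $E_m=\mathbf C/(\cO_K+m^{-1}\Z)$, which has endomorphism ring $\fo_m$. We evaluate $\phi$ on conjugates of $E_m$ by reducing them at a fixed prime above $N$. Put
$$\Theta_\psi=\sum_{\sigma\in\Gal(K[c(\psi)]/K)}\psi(\sigma)\phi(\sigma E_{c(\psi)}).$$

\begin{prop}\label{prop:gross}
We have $c(\psi)\sqrt{D_K}\,L(f/K,\psi,1)/\Omega_f^+\Omega_f^-\sim\eta\,\Theta_\psi^2$.
\end{prop}
\begin{proof}
Gross's formula, in the generality of \cite[Theorem 1.2]{CST}, states that up to powers of $2$ and $3$
$$c(\psi)\sqrt{|D_K|}\,L(f/K,\psi,1)=8\pi^2(f,f)\,\Theta_\psi\Theta_{\psi^{-1}}/\langle\phi,\phi\rangle .$$
Choose an element of the decomposition group at $N$ which is non-trivial on $K$. It sends $\sigma E_m$ to $\sigma^{-1}\sigma_0E_m$ for a fixed $\sigma_0$. It acts on $S$ by a power of Frobenius, which preserves $\phi$ because $a_N=1$. Hence $\Theta_{\psi^{-1}}\sim\Theta_\psi$, and we conclude by Proposition \ref{prop:periods}.
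\end{proof}

For $p\mid m$, let $P_m\in Y_0(p)(K[m])$ be the natural isogeny $E_{m/p}\to E_m$. We recall the standard relations between these points (cf.\ \cite[\S3]{Gr}).
\begin{enumerate}
\item[(R1)] The conjugates of $P_{mp}$ over $K[m]$ are the isogenies of degree $p$ with source $E_m$, other than the dual of $P_m$.
\item[(R2)] If $q\nmid m$ is inert, then $\Tr_{K[mq]/K[m]}P_{mq}=T_qP_m$. Moreover $P_{mq}$ is congruent to the $q$-th power Frobenius of $P_m$ at every prime above $q$.
\end{enumerate}

Put $\phi^\dagger(E\to E')=\phi(E')-\alpha^{-1}\phi(E)$. Since $a_p-p-1=(\alpha-1)(1-p/\alpha)$, we have
\begin{equation}\label{eq:dagger}
\phi^\dagger(E\to E')=\phi(E'-E)+(\alpha-p)^{-1}\phi((T_p-p-1)E)\in\cO .
\end{equation}
The last term is constant modulo $\varpi$, because $\phi(I\Z[S]^0)\subset\varpi\cO$. By (R1), there is $\Theta\in\Lambda$ such that, modulo any given open ideal and for all large $n$,
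$$\Theta\equiv\alpha^{-n}\sum_{\sigma\in\Gal(K[cp^n]/K)}\Psi(\sigma)\phi^\dagger(\sigma P_{cp^n}).$$

\begin{lem}\label{lem:interp}
We have $\Theta(0)\sim\Theta_\psi\prod_{v\mid p}(1-\psi(v)\alpha_v^{-1})$, and the product is non-zero.
\end{lem}
\begin{proof}
If $c(\psi)=cp^n$ with $n\geq1$, compute at level $cp^n$. The terms involving $E_{cp^{n-1}}$ sum to zero. If $c(\psi)=c$, compute at level $cp$. With $w=[\fo_c^\times:\fo_{cp}^\times]\leq3$, we have
$$w\Tr E_{cp}=T_pE_c-\sum_{v\mid p,\ \deg v=1}\Fr_vE_c,\qquad w[K[cp]:K[c]]=p-\chi_{D_K}(p).$$
This produces the factor $\alpha-\sum_{\deg v=1}\psi(v)+\chi_{D_K}(p)\alpha^{-1}$, which is $\alpha$ times the product. The product is non-zero since $\alpha$ is not a root of unity.
\end{proof}

\section{Congruence formula for the theta element}\label{sec:cong}

For an isogeny $\varphi:E\to E'$ whose degree is invertible on the base, put
$$u(\varphi)=\Delta(E',\omega')/\Delta(E,\varphi^*\omega'),\qquad\delta(\varphi)=(\deg\varphi)^{-6}u(\varphi).$$
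Both are multiplicative under composition, and $\delta([m])=1$. By the product expansion of $\Delta$, the product of $u$ over the $\ell+1$ isogenies of prime degree $\ell$ with a given source is the constant $\pm\ell^{12}$. View $u$ as a unit on $Y_0(p)_{\Z[1/p]}$ and extend it multiplicatively to divisors. Using (R1), we get
\begin{equation}\label{eq:unit}
u(T_\ell P)=u(P)^{\ell+1}\quad(\ell\neq p),\qquad \mathrm{Norm}_{K[mp]/K[m]}\,u(P_{mp})=\pm u(P_m).
\end{equation}

Let $r\in Q\cup\{N\}$, so that $p\mid r^2-1$. Fix a prime above $r$ and an identification $\mu_p\simeq\F_p$. Define $\log_r:\F_{r^2}^\times\to\F_p$ by $w\mapsto w^{(r^2-1)/p}$. Supersingular curves and their isogenies can all be defined over $\F_{r^2}$. So $h_r=\log_r\circ\,u$ is a function on the supersingular points of $Y_0(p)$ in characteristic $r$.

\begin{lem}\label{lem:h}
We have $\bar\phi^\dagger=bh_N+b'$ for some $b\in\F^\times$ and $b'\in\F$. No $h_r$ is constant.
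\end{lem}
\begin{proof}
Consider an endomorphism of $E\in S$ acting on the Lie algebra by $a\neq0$. Its degree is $a^{N+1}$ modulo $N$, so $\delta=a^{-6(N-1)}$ is killed by $\log_N$. Any two elements of $S$ are linked by an isogeny of $p$-power degree. Hence there is a function $\lambda:S\to\F_p$ with $\log_N\delta(E\to E')=\lambda(E')-\lambda(E)$. It satisfies
$$\lambda((T_\ell-\ell-1)E)=-6(\ell-1)\log_N\ell\qquad(\ell\ne N).$$
This is non-zero for some $\ell$, so $\lambda$ is not constant. The restriction of $\lambda$ to $\Z[S]^0$ is killed by every $T_\ell-\ell-1$. It is also killed by $U_N-1$, as Frobenius multiplies it by $N\equiv1$. Since $\Z[S]^0/\fP$ has order $p$, this restriction is proportional to $\bar\phi$. The first assertion now follows from \eqref{eq:dagger}.

Suppose $h_r$ is constant. As $\delta(\hat\varphi)=\delta(\varphi)^{-1}$, the function $\log_r\delta$ then vanishes on all isogenies of $p$-power degree. For $r=N$, this would make $\lambda$ constant. For $r\in Q$, the map $\log_r$ kills $\F_r^\times$, so $\log_r\delta=12\log_ra$ on endomorphisms. By strong approximation, every element of norm one in $\F_{r^2}$ has the form $a/p^j$ for an endomorphism of degree $p^{2j}$. This is a contradiction, since $p\mid r+1$.
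\end{proof}

Let $\bs=((x_q,y_q))_{q\in Q}$ be any family of non-zero vectors in $\F^2$. With $D_q=\sum_{i=0}^qi\sigma_q^i$, define
$$Z_n(\bs)=\sum_{A\subset Q}\Big(\prod_{q\in Q\smallsetminus A}x_q\prod_{q\in A}y_qD_q\Big)P_{c_1p^n\prod_{q\in A}q}\qquad(n\geq1).$$
By (R2), \eqref{eq:unit} and the identity $(\sigma_q-1)D_q=q+1-\Tr_{G_q}$, we have
\begin{equation}\label{eq:der}
u((\sigma_q-1)D_qP_{mq})=(u(P_{mq})/u(P_m))^{q+1}.
\end{equation}
Thus $u(Z_n(\bs))\in K[cp^n]^\times\otimes\F$ is fixed by every $G_q$, and descends uniquely to $K[c_1p^n]^\times\otimes\F$. These elements are norm compatible. Their corestrictions, twisted by $\Psi$, define a class
$$\kappa(\bs)\in H^1(K,\Lb(\Psi)(1)),$$
which is unramified outside $pc_1$ and the primes $q\in Q$ with $y_q\neq0$.

For $r\in Q\cup\{N\}$, the group $G_{K_r}$ acts trivially on $\Lb(\Psi)(1)$, so local classes are homomorphisms to $\Lb$. If $r=N$ or $y_r=0$, let $\log_r\kappa(\bs)\in\Lb$ be the value of $\kappa(\bs)$ on the $r^2$-th power Frobenius. Modulo any open ideal and for large $n$, Kummer theory gives
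\begin{equation}\label{eq:log}
\log_r\kappa(\bs)\equiv\sum_{\sigma\in\Gal(K[c_1p^n]/K)}\bar\Psi(\sigma)h_r(\sigma Z_n(\bs)),
\end{equation}
where each $\sigma$ is lifted arbitrarily to $K[cp^n]$.

\begin{prop}\label{prop:cong}
The element $\theta=\Theta\prod_{q\in Q}\varpi^{-m_q}$ lies in $\Lambda$, and $\bar\theta=b\log_N\kappa(\bs_\psi)$.
\end{prop}
\begin{proof}
By (R2), for $q\in Q$ and any $\sigma$,
$$\sum_{i=0}^q\zeta_q^i\,\phi^\dagger(\sigma\sigma_q^iP_{mq})=a_q\phi^\dagger(\sigma P_m)+\sum_{i=0}^q(\zeta_q^i-1)\phi^\dagger(\sigma\sigma_q^iP_{mq}).$$
The coefficients on the right are divisible by $\varpi^{m_q}$, and the quotients reduce to $x_q$ and $iy_q$. Apply this for each $q$ in turn. We find that $\theta$ is integral, and that $\bar\theta$ is given by the sum \eqref{eq:log} for $\bs_\psi$, with $\bar\phi^\dagger$ in place of $h_r$. Now use Lemma \ref{lem:h}. The constant $b'$ does not contribute, since $\sum_\sigma\bar\Psi(\sigma)$ tends to $0$ with $n$.
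\end{proof}

\begin{lem}\label{lem:koly}
Let $q\in Q$, and let $\bs'$ be obtained from $\bs$ by replacing $(x_q,y_q)$ with $(1,0)$. The values of $\kappa(\bs)$ on $(\Fr_q,\sigma_q)$ are $(x_q,-y_q)\cdot\log_q\kappa(\bs')$.
\end{lem}
\begin{proof}
This is Kolyvagin's computation. Let $w=u(P_m)$ and $w'=u(P_{mq})$, or simultaneous conjugates of them. Write $z=(D_qw')\beta^p$ with $z\in K[m]$ and $\beta\in K[mq]$. By \eqref{eq:der}, we have $\sigma_q\beta/\beta=(w/w')^{(q+1)/p}$.

In the completion of $K[mq]$ above $q$, the unit $D_qw'$ is congruent to $w'^{\,q(q+1)/2}$, so it is the $p$-th power of a unit. Thus $\Fr_q$ fixes $z^{1/p}$. Since $w'\equiv w^q$ by (R2), we also get
$$\sigma_q(z^{1/p})/z^{1/p}\equiv\sigma_q\beta/\beta\equiv w^{-(q^2-1)/p}.$$
The Kummer characters of $w$ and $z$ therefore take the values $(\log_qw,0)$ and $(0,-\log_qw)$. The lemma follows by linearity, as $q$ splits completely in $K[cp^n/q]/K$.
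\end{proof}

\section{Non-vanishing modulo $p$}\label{sec:nonvan}

\begin{prop}\label{prop:nonvan}
If $r=N$, or if $r\in Q$ and $y_r=0$, then $\log_r\kappa(\bs)\neq0$.
\end{prop}

We first prove a lemma on the Bruhat--Tits tree at a prime $q\neq p$. Balls may be centred at a vertex or at the midpoint of an edge.

\begin{lem}\label{lem:tree}
Let $\mathcal V$ be a smooth $\overline\F_p$-representation of $\mathrm{PGL}_2(\Q_q)$ with $\mathcal V^{\SL_2(\Q_q)}=0$. Let $x\mapsto h_x$ be a non-zero equivariant map from the vertices to $\mathcal V$. Let $b\neq0$ be a function on the vertices. Suppose either that $b$ is supported on an edge, or that $b$ is supported in a ball and $b(x)\ne b(x')$ for two vertices of the boundary sphere having a common neighbour. Then $\sum_xb(x)h_x\neq0$.
\end{lem}
\begin{proof}
A choice of end identifies the vertices with the discs $a+q^j\Z_q\subset\Q_q$. We can arrange that $b$ is supported on discs with $j\leq0$, and that $a\mapsto b(a+\Z_q)$ is not invariant under $q^{-1}\Z_q$. This is clear for an edge. For a ball, take an end whose ray from the centre starts towards neither $x$ nor $x'$.

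Let $U=q^{-i}\Z_q$, with $i$ large, act by translations. Some character $\nu$ of $U/\Z_q$, non-trivial on $q^{-1}\Z_q$, satisfies $\sum_ab(a+\Z_q)\nu(a)\neq0$. Its projector $e_\nu$ kills $h_x$ whenever $j<0$. If $\sum b(x)h_x=0$, it follows that $e_\nu h_{\Z_q}=0$. Conjugating by diagonal units gives the same for every character non-trivial on $q^{-1}\Z_q$. So $h_{\Z_q}$ is fixed by the translations by $q^{-1}\Z_q$. Together with $\SL_2(\Z_q)$, these generate $\SL_2(\Q_q)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonvan}]
Let $B\supset K$ be the endomorphism algebra of the reduction of $E_1$ at $r$. For $q\neq r$, identify $B_q$ with $\End_{\Q_q}(K_q)$. Let $\cS$ be the space of smooth $\overline\F_p$-valued functions on $B^\times\backslash\widehat B^\times/\widehat\Q^\times$, and $\cS_0$ the subspace of those factoring through the reduced norm $\nr$. The quotient $\cS/\cS_0$ has no $\SL_2(\Q_q)$-invariants. Indeed, this group is perfect and acts trivially on $\cS_0$, so an invariant class consists of invariant functions. These lie in $\cS_0$ by strong approximation.

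By Deuring's correspondence, $h_r\in\cS$. It is not in $\cS_0$ by Lemma \ref{lem:h}, since its level group has norm $\widehat\Z^\times$. With a suitable normalization of the reciprocity map, the conjugate of $P_m$ by $t\in\widehat K^\times$ reduces to the point given by $t$ times the lattices of $P_m$. Write $\cO_K=\Z+\Z\omega$, and let $g\in B_p^\times$ fix $\omega$ and send $1$ to $p^{-1}$. Then the $p$-component of $P_m$ is $g^{\ord_pm}$.

We next isolate the genus subgroup. Let
$$G=\Gal(K[c_1p^\infty]/K)=\widehat K^\times\big/K^\times\widehat\Q^\times\textstyle\prod_{q\neq p}\fo_{c_1,q}^\times,$$
and let $G_0$ be its finite torsion subgroup. As $K^\times\cap\Q_p^\times=\Q^\times$, the group $\bigoplus_{q\neq p}K_q^\times/\Q_q^\times\fo_{c_1,q}^\times$ embeds in $G$. Let $\bigoplus A_q$ be its torsion subgroup. Choose a set $\mathcal R\ni1$ of ideles representing $G_0/\bigoplus A_q$. Their $p$-components are pairwise distinct modulo $K^\times\Q_p^\times$: otherwise a ratio of two of them would be a torsion element of the direct sum.

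For $q\nmid pr$, define a function on the tree at $q$ by
$$b_q=\sum_{t\in A_q}\bar\psi(t)[t\fo_{c_1,q}]\quad(q\notin Q),\qquad b_q=x_q[\cO_{K,q}]+y_qD_q[\fo_q\otimes\Z_q]\quad(q\in Q).$$
Each $b_q$ satisfies the hypothesis of Lemma \ref{lem:tree}. There are three cases.
\begin{itemize}
\item If $q\nmid c$, or if $q\in Q$ and $y_q=0$, it is supported on an edge.
\item Suppose $q\mid c_1$, and either $q^2\mid c_1$ or $q$ ramifies in $K$. Then $\fo_{c_1/q,q}^\times/\fo_{c_1,q}^\times$ has order $q$, so $\bar\psi$ is non-trivial on it. The orbit of $\fo_{c_1,q}$ under this group consists of neighbours of one vertex, and $b_q$ is supported on a sphere.
\item In the remaining cases, $b_q$ is supported within distance $1$ of $\cO_{K,q}$ and is not constant on its neighbours. For split $q$, this is because it vanishes on exactly two of them.
\end{itemize}
Apply all the $b_q$ to $h_r$ by right translation; almost all act as the identity. By Lemma \ref{lem:tree}, used one prime at a time, the result $h'$ is not in $\cS_0$.

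The group $A_r$ is trivial unless $r=N$ ramifies. In that case it has order $2$, fixes $h_N$ and is killed by $\psi$. Now take $n$ large and project \eqref{eq:log} to the group ring of $\Gal(K[c_1p^n]/K)/G_0$. The coefficient at $t\in\widehat K^\times$ is a non-zero multiple of
\begin{equation}\label{eq:coef}
\sum_{\rho\in\mathcal R}\bar\psi(\rho)h'(t\rho g^n).
\end{equation}

Put $\varepsilon=\chi_{D_K}\circ\nr$, and let $X_U=B^\times\backslash\widehat B^\times/U$ for a compact open subgroup $U$ fixing $h'$ and $\varepsilon$. We claim that $h'$ is non-constant on some fibre $\mathcal F$ of $\nr:X_U\to\Q_{>0}\backslash\widehat\Q^\times/\nr U$ on which $\varepsilon=1$. If not, then $(1+\varepsilon)h'\in\cS_0$. Apply $T_\ell$ for a large inert prime $\ell\not\equiv-1\pmod p$. By \eqref{eq:unit} we get $(1-\varepsilon)h'\in\cS_0$, and so $h'\in\cS_0$. This proves the claim.

Finally, we use the theorem of Cornut and Vatsal \cite[Corollary 2.10]{CV}. Under our condition on $\mathcal R$, it states that for all large $n$ the set $\{(t\rho g^n)_\rho:t\in\widehat K^\times\}\subset X_U^{\mathcal R}$ is a union of fibres of the componentwise norm. For even $n$, some $tg^n$ lies in $\mathcal F$. By changing $t$, we can then move the coordinate $\rho=1$ freely in $\mathcal F$ while fixing the others. So \eqref{eq:coef} is not always zero.
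\end{proof}

\section{Local computations}\label{sec:local}

Let $F$ be a number field. Let $Y$ be a finite free $\cO$-module on which $G_F$ acts through a finite quotient, and $Y^*$ its dual. For $v\nmid p$, the group $H^1(F_v,T_Y)$ is finite. For $v\mid p$, the group $H^1_f(F_v,T_Y)$ is the saturation of $H^1(F_v,T_Y^+)$. Put $\eul_v(A)=\ord\det(1-\Fr_v\mid A^{I_v}[1/p])$, where $I_v$ is the inertia group. For $v\nmid p$, define
$$e_v(Y)=\lg H^1(F_v,T_Y),\qquad t_v(Y)=e_v(Y)-\eul_v(T_Y).$$
Thus $t_v$ is the length of $H^1/H^1_{\mathrm{ur}}$, the usual Tamagawa exponent. For $v\mid p$, define
\begin{align*}
e_v(Y)&=\lg H^2(F_v,T_Y^+)+\lg\big(H^1_f(F_v,T_Y)/H^1(F_v,T_Y^+)\big),\\
t_v(Y)&=e_v(Y)-\eul_v(T_Y^-)-\eul_v(T_{Y^*}^-).
\end{align*}
These definitions are compatible with Shapiro's lemma.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item Let $v\nmid N$. Then $t_v(Y)=0$ if $Y$ is unramified at $v$, or if $Y$ is a character whose reduction is ramified at $v$.
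\item We have $t_\fN(\psi)=\ord\eta$. The image of $H^1(K_\fN,T)$ in $H^1(K_\fN,\bar T)$ projects isomorphically onto $H^1(K_\fN,\F)$.
\item For $q\in Q$, we have $t_q(\psi)=2m_q$. The image of $H^1(K_q,T_\psi)$ in $H^1(K_q,\F)\oplus H^1(K_q,\F(1))$ is the sum of the lines spanned by $(x_q,y_q)$ and $(x_q,-y_q)$ respectively. Here $\bs=\bs_\psi$, and classes are given by their values on $(\Fr_q,\sigma_q)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is clear for $v\nmid p$. For $v\mid p$, the group $H^2(T_Y^+)$ is dual to $H^0(W^-_{Y^*})$, where $W^-=T^-\otimes\Q_p/\Z_p$. The quotient $H^1_f(T_Y)/H^1(T_Y^+)$ embeds in $H^1(T_Y^-)_{\mathrm{tors}}\simeq H^0(W_Y^-)$. Both $H^0$'s vanish in the ramified case.

In the unramified case, their lengths are the two Euler terms. It remains to see that $H^1_f(T_Y)\to H^1_{\mathrm{ur}}(T_Y^-)$ is onto. Over an unramified extension trivializing $Y$, this follows from the surjectivity of reduction on points of $J_0(N)$. We conclude because corestriction is onto on $H^1$ of finite fields.

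(2) The $N$-adic uniformization and the freeness of $\Z[S]^0_\fP$ give an exact sequence $0\to\cO(1)\to T\to\cO\to0$ of $G_{K_\fN}$-modules. By (M2), its class $\mathbf q\in K_\fN^\times\widehat\otimes\cO$ has valuation $\sim\eta$. As $H^1(T)$ is finite and $H^1(\cO)$ is torsion-free, we get $H^1(T)=(K_\fN^\times\widehat\otimes\cO)/\mathbf q$. This gives $t_\fN$. It also shows that the image in $H^1(\bar T)$ is $H^1(\bar L)$, where $\bar L\subset\bar T$ is the toric line. The Shimura subgroup injects into the component group, so $\bar L\neq\F(1)$. Hence $\bar L$ projects isomorphically onto $\F$.

(3) The eigenvalues of the Frobenius of $\Q_q$ on $T$ are $\beta_+\equiv1$ and $\beta_-\equiv-1$, and their eigenlines lift $\F$ and $\F(1)$. So $T_\psi$ is locally a sum of two characters $\chi_\pm$, with values $(\beta_\pm^2,\zeta_q)$. We have $\beta_\pm^2-1=a_q\beta_\pm-(q+1)$ and $\ord(q+1)\geq\ord p>m_q$. Hence $H^1(K_q,\cO(\chi_\pm))$ is cyclic of length $m_q$, generated by the cocycle $\varpi^{-m_q}(\chi_\pm-1)$. This cocycle reduces to $(\pm x_q,y_q)$.
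\end{proof}

\section{Selmer complex computation}\label{sec:selmer}

\subsection{Background on Selmer complexes}
We use Selmer complexes and their duality as in \cite[Chapter 6]{Ne06}. A local condition is \emph{relaxed} if it is the whole local complex, and \emph{strict} if it is zero. The condition \emph{given by} a submodule $\mathcal L\subset H^1$ consists of all $0$-cochains and the $1$-cocycles with class in $\mathcal L$. Over a field, its dual is the condition given by $\mathcal L^\perp$.

Call a complex \emph{torsion} if its cohomology is. Over a discrete valuation ring, we then put $\chi=\sum(-1)^i\lg H^i$. A perfect torsion complex over a regular local ring has a characteristic element $\prod\mathrm{char}(H^i)^{(-1)^i}$, defined up to a unit. By \cite[Theorem 3]{KM}, this element commutes with every base change after which the complex is still torsion.

For a representation $Y$ of some $\Gal(K[m]/K)$, put
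$$\BSD(Y)=\lg\Sel(K,W_{Y^*})-\lg H^0(K,W_Y)-\lg H^0(K,W_{Y^*})+\sum_vt_v(Y).$$
Conjugation by $\tau$ shows that $\BSD(\psi)$ is the right-hand side in Theorem \ref{thm:main}. Let $\cC(Y)$ be the Selmer complex of $T_Y$ with condition $R\Gamma(K_v,T_Y^+)$ at $v\mid p$, and strict condition at the other $v\mid Nm$.

\begin{lem}\label{lem:euler}
The complex $\cC(Y)$ is torsion if and only if $\Sel(K,W_Y)$ is finite. In that case $\chi(\cC(Y))=\BSD(Y)+\sum_{v\mid Npm}(e_v-t_v)$, and $\BSD(Y)$ depends only on $Y[1/p]$.
\end{lem}
\begin{proof}
Consider the conditions given by $H^1_f$ at all $v\mid Npm$. By Poitou--Tate duality, the resulting complex has cohomology $H^1_f(K,T_Y)$, $\Sel(K,W_{Y^*})^\vee$ and $H^0(K,W_{Y^*})^\vee$ in degrees $1,2,3$. The Selmer groups of $Y$ and $Y^*$ have the same corank, by conjugation. When they are finite, $H^1_f(K,T_Y)=H^0(K,W_Y)$. Passing to the conditions defining $\cC(Y)$ adds $e_v$ to $\chi$ at each $v$.

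Now let $Z$ be the quotient of two lattices in $Y[1/p]$. By Tate's formulas, the global cohomology of $T\otimes Z$ has $\chi=-2\lg Z$, and so does $\bigoplus_{v\mid p}R\Gamma(K_v,T^-\otimes Z)$. The local terms at $v\nmid p$ have $\chi=0$. So $\chi(\cC(Y))$ does not depend on the lattice. Neither do the $e_v-t_v$.
\end{proof}

Let $\cC$ be the Selmer complex of $T\otimes\Lambda(\Psi)$ with the following conditions:
\begin{itemize}
\item $R\Gamma(K_v,T^+\otimes\Lambda(\Psi))$ at $v\mid p$;
\item strict at $v\mid c_1$;
\item given by the whole of $H^1=H^1(K_v,T_\psi)\otimes\Lambda$ at $v\in Q\cup\{\fN\}$.
\end{itemize}
The primes in the last line split completely in the anticyclotomic $\Z_p$-extension. We write $\bar\cC$ and $\cC_x$ for the derived reductions of $\cC$ modulo $\varpi$ and $X-x$.

\subsection{The Selmer complex of $\Lb(\Psi)(1)$}
Let $\cP(\bs)$ be the Selmer complex of $\Lb(\Psi)(1)$ which is relaxed at $v\mid pc_1$, given by the line $\Lb\cdot(x_q,-y_q)$ at $q\in Q$, and given by the unramified line at $\fN$. For $r\in Q\cup\{N\}$, let $\cP^r(\bs)$ be obtained by replacing the line at $r$ with the submodule $0$. By Lemma \ref{lem:koly}, $\kappa(\bs)$ defines a morphism $\Lb[-1]\to\cP(\bs)$. Let $\mathcal Z(\bs)$ be its cone.

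\begin{prop}\label{prop:GL1}
The complex $\mathcal Z(\bs)$ is torsion with $\chi=0$. The complex $\cP^N(\bs)$ is torsion with $\chi=\ord_X\log_N\kappa(\bs)$.
\end{prop}
\begin{proof}
Suppose that $\kappa(\bs)$ has coordinate $\beta\neq0$ on the line at $r$. Then there is an exact triangle
\begin{equation}\label{eq:tri}
\cP^r(\bs)\to\mathcal Z(\bs)\to(\Lb/\beta)[-1].
\end{equation}
So the first assertion implies the second, by Proposition \ref{prop:nonvan}. Next, let $q$ and $\bs'$ be as in Lemma \ref{lem:koly}. Then $\cP^q(\bs)=\cP^q(\bs')$, and both classes have coordinate $\log_q\kappa(\bs')\neq0$. By \eqref{eq:tri}, the first assertion holds for $\bs$ if it holds for $\bs'$. We may thus assume that every $(x_q,y_q)$ is $(1,0)$. Then $\cP(\bs)=R\Gamma(\cO_K[1/pc_1],\Lb(\Psi)(1))$.

Choose a ring class character $\psi_1$ with $\bar\psi_1=\bar\psi$, whose conductor has prime-to-$p$ part exactly $c_1$. This is possible because the inertia groups at the primes dividing $c$ form a direct product in $\Gal(K[cp^\infty]/K)$. Let $\Lambda_2$ be the Iwasawa algebra of the $\Z_p^2$-extension of $K$, and $\Psi_2$ the product of $\psi_1$ and the tautological character. Fix an integer $a$ prime to $6pc_1$ with $a^2\not\equiv1\pmod p$. Let $\vartheta_a$ be Kato's function on $E_1$ with divisor $a^2(0)-E_1[a]$ \cite[\S1]{Ka}. The elliptic units $\vartheta_a(1/c_1p^n)$ define a morphism
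$$\zeta:\Lambda_2[-1]\to R\Gamma(\cO_K[1/pc_1],\Lambda_2(\Psi_2)(1)).$$
The main conjecture for $K$ states that the cone of $\zeta$ is torsion with trivial characteristic element. It is due to Rubin \cite{Ru}, and for arbitrary $p$ and $\psi_1$ to Johnson-Leung and Kings \cite[Theorem 5.2]{JLK}. (The usual factor $a^2-\sigma_{(a)}$ is a unit here.)

We check that $\zeta$ specializes to a non-zero scalar multiple of $\kappa(\bs)$ under $\Lambda_2\to\Lb$. The distribution relation for $E_1\to E_d$, evaluated at the origin, gives $\prod_{0<j<d}\vartheta_a(j/d)^{12}=u(E_1\to E_d)^{a^2-1}$. For $m=c_1p^n$, M\"obius inversion yields
$$\prod_{j\in(\Z/m)^\times}\vartheta_a(j/m)^{12}=\prod_{d\mid c_1}u(P_{dp^n})^{(a^2-1)\mu(c_1/d)}.$$
The left side is the $24$th power of the norm of $\vartheta_a(1/m)$ from the ray class field to $K[m]$. On the right, the terms with $d\neq c_1$ disappear in the twisted trace, because $\psi_1$ is non-trivial on $\Gal(K[m]/K[dp^n])$. This proves the claim, so $\mathcal Z(\bs)$ is the base change of the cone of $\zeta$.

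By Proposition \ref{prop:nonvan}, $\kappa(\bs)$ is not torsion. Hence $\mathcal Z(\bs)\otimes\F((X))$ has cohomology only in degrees $1$ and $2$. After localization at $\ker(\Lambda_2\to\Lb)$, the cone of $\zeta$ is therefore represented by a single square matrix. Its determinant is a unit, by the main conjecture. So $\mathcal Z(\bs)$ is torsion, and base change gives $\chi=0$.
\end{proof}

\subsection{Computation of $\chi(\bar\cC)$}

\begin{prop}\label{prop:residual}
We have $\bar\theta\neq0$, and $\bar\cC$ is torsion with $\chi(\bar\cC)=2\ord_X\bar\theta$.
\end{prop}
\begin{proof}
By Propositions \ref{prop:cong}, \ref{prop:nonvan} and \ref{prop:GL1}, we have $\bar\theta\ne0$ and $\chi(\cP^N(\bs_\psi))=\ord_X\bar\theta$.

At $v\in Q\cup\{\fN\}$, the condition of $\bar\cC$ is given by the image of $H^1(K_v,T_\psi)\otimes\Lambda$, described in Lemma \ref{lem:local}. The split sequence $0\to\F(1)\to\bar T\to\F\to0$ thus yields an exact triangle $\cP'\to\bar\cC\to\cP''$, with the following terms.

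The complex $\cP'$ is $\cP^N(\bs_\psi)$, except that it is strict at $v\mid c_1$. This does not change $\chi$. Indeed, $R\Gamma(K_v,\Lb(\Psi)(1))$ is acyclic if $\bar\psi$ is ramified at $v$. Otherwise $v$ is split over $\Q$, has norm $\equiv1\pmod p$, and satisfies $\bar\Psi(\Fr_v)\ne1$. Then $H^0=0$, while $H^1$ and $H^2$ are both isomorphic to $\Lb/(\bar\Psi(\Fr_v)-1)$.

The complex $\cP''$ is the Selmer complex of $\Lb(\Psi)$ which is strict at $v\mid pc_1$, given by the line through $(x_q,y_q)$ at $q\in Q$, and given by all of $H^1$ at $\fN$. The cup product at $q$ is alternating, so each line is its own orthogonal. Conjugation by $\tau$ exchanges the lines through $(x_q,\pm y_q)$. Hence $\cP''$ is dual, in degree $3$, to the conjugate of $\cP^N(\bs_\psi)$. It is therefore torsion with the same $\chi$.
\end{proof}

\section{An upper bound for Selmer groups}\label{sec:ES}

\begin{prop}\label{prop:ES}
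For each $0<\varepsilon<1$ there is a constant $C_\varepsilon$ such that
$$(1-\varepsilon)\chi(\cC_x)\leq2\ord\Theta(x)+C_\varepsilon$$
for all $x\in\varpi\cO$ such that $\cC_x$ is torsion and $\Theta(x)\neq0$.
\end{prop}

Let $\xi:G_K\to\cO^\times$ be the specialization of $\Psi$ at $x$. For $k\geq1$, put $R=\cO/\varpi^k$ and $M=M_k=(T/\varpi^k)(\xi)$. In this section $C$ denotes a constant, which may change from line to line but depends only on $f$, $\cO$, $K$ and $\psi$.

\subsection{Uniform bounds}
Let $\rho$ be the action of $G_\Q$ on $T$, and let $e_+,e_-$ be a basis with $\tau e_\pm=\pm e_\pm$. By Ribet's theorem \cite{Ri76}, $\rho$ is absolutely irreducible on $G_{K^{\mathrm{ab}}}$ after inverting $p$, and some $g\in G_K$ acts by a scalar of infinite order. We deduce the first two of the following facts.
\begin{enumerate}
\item[(B1)] There are a constant $C_0$ and elements $y_{ij}\in\cO[G_{K^{\mathrm{ab}}}]$, for $i,j\in\{+,-\}$, such that $\rho(y_{ij})$ is $\varpi^{C_0}$ times the elementary matrix $E_{ij}$.
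\item[(B2)] The element $g\tau g\tau$ is trivial on all ring class fields, and acts on $T$ by a scalar $\neq1$. In particular $\varpi^C$ kills $H^0(K,M)$.
\item[(B3)] For $v\mid Nc$, the groups $H^i(K_v,M)$ have length at most $C$. Indeed, $\xi=\psi\neq1$ on inertia at $v\mid c$, and $\xi=1$ on $G_{K_\fN}$.
\item[(B4)] For $w\mid v\mid p$, the groups $H^0(K_v,M^-)$ and $H^1_{\mathrm{ur}}(K[cp^n]_w,T^-/\varpi^k)$ have length at most $C$. Indeed, $K[cp^\infty]$ has finite residue fields above $p$, and $\alpha$ is not a root of unity.
\end{enumerate}

\subsection{Auxiliary primes}
An \emph{auxiliary prime} is a prime $\ell\nmid NpcD_K$, together with a sign $\epsilon_\ell$ and a Frobenius element $F_\ell$ which acts as $\tau$ on $K$ and on $T/\varpi^k$. Then $\ell+1=a_\ell=0$ in $R$, and $G_{K_\ell}$ acts trivially on $M$. Put $H^1_{\mathrm{ord}}=\Hom(G_{K_\ell},Re_{-\epsilon_\ell})$. Let $\fin_\ell:H^1_{\mathrm{ur}}\to R$ be the $e_{\epsilon_\ell}$-coordinate of the value at $F_\ell^2$. Let $\partial_\ell:H^1_{\mathrm{ord}}\to R$ be the value at a generator of tame inertia. Both maps are onto, with kernel $H^1_{\mathrm{ur}}\cap H^1_{\mathrm{ord}}$.

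For a squarefree product $\fn$ of auxiliary primes, let $\Sel_\fn=\Sel_\fn(M)\subset H^1(K,M)$ consist of the classes which die in $H^1(K_v,M^-)$ for $v\mid p$, lie in $H^1_{\mathrm{ord}}$ at $\ell\mid\fn$, and are unramified elsewhere.

The representation $\varrho=\mathrm{Ind}_K^\Q\xi$ is orthogonal, so $\widetilde M=T/\varpi^k\otimes\varrho$ is symplectic. Through $H^1(K,M)=H^1(\Q,\widetilde M)$, the local Tate pairings are symmetric, and each of our local conditions is its own orthogonal. The next lemma is as in \cite[\S2.2]{Ho}.

\begin{lem}\label{lem:parity}
For $\ell\nmid\fn$, we have $\lg\fin_\ell(\Sel_\fn)+\lg\partial_\ell(\Sel_{\fn\ell})=k$, and the two maps have the same kernel.
\end{lem}
\begin{proof}
The assertion on kernels is clear. The quotient of $H^1_{\mathrm{ur}}+H^1_{\mathrm{ord}}$ by $H^1_{\mathrm{ur}}\cap H^1_{\mathrm{ord}}$ is a hyperbolic plane $R^2$. By global duality, the Selmer group with condition $H^1_{\mathrm{ur}}+H^1_{\mathrm{ord}}$ at $\ell$ has image $L=L^\perp$ in it. For $(a,b),(a',b')\in L$, we get $ab=a'b'=ab'+a'b=0$. One of $a,a'$ divides the other, so $ab'=0$. Thus $(a,0)\in L^\perp=L$. So $L$ is the sum of its intersections with the two axes, and it has length $k$.
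\end{proof}

\begin{lem}\label{lem:cheb}
If $z\in H^1(K,M)$ has order $\varpi^d$, there are infinitely many auxiliary primes $\ell$ such that $\fin_\ell z$ has order at least $\varpi^{d-C}$.
\end{lem}
\begin{proof}
View $z$ in $H^1(\Q,\widetilde M)$, and let $L$ be the field cut out by $T/\varpi^k$ and $\varrho/\varpi^k$. By (B2) and Sah's lemma, $\varpi^C$ kills $H^1(L/\Q,\widetilde M)$. So the $\cO$-span $M'$ of $z(G_L)$ has exponent at least $\varpi^{d-C}$.

The module $M'$ is Galois stable. By (B1), it contains both $e_+\otimes w$ and $e_-\otimes w$ for some $w$ of order at least $\varpi^{d-C}$. One of the elements $(1+\tau)(e_\pm\otimes w)=e_\pm\otimes(w\pm\tau w)$ has the same order as $w$. Hence, for some $\sigma\in G_L$, the element $z((\tau\sigma)^2)=(1+\tau)z(\sigma)$ has order at least $\varpi^{d-C}$. Being $\tau$-invariant, it has the same order as its projection to $M$. By Chebotarev's theorem, choose $F_\ell$ to agree with $\tau\sigma$ on the extension of $L$ cut out by $z$. Then choose $\epsilon_\ell$ to select a coordinate of maximal order.
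\end{proof}

\begin{lem}\label{lem:lift}
If $z\in\Sel_\fn(M_k)$ is killed by $\varpi^i$, with $i\le k$, then $\varpi^Cz$ comes from $\Sel_\fn(M_i)$ under $M_i\hookrightarrow M_k$.
\end{lem}
\begin{proof}
The image of $z$ in $H^1(K,M_{k-i})$ dies in $H^1(K,M_k)$, so it is killed by $\varpi^C$, by (B2). Thus $\varpi^Cz$ comes from a class in $H^1(K,M_i)$. This class satisfies the local conditions at $v\nmid Npc$. By (B3) and (B4), a bounded multiple of it satisfies the others.
\end{proof}

\subsection{Reciprocity laws}
Consider a maximal order in the quaternion algebra of discriminant $N\fn$. If $\fn$ has an even number of prime factors, we call $\fn$ \emph{even} and let $X_\fn$ be the finite set of ideal classes. Otherwise, let $X_\fn$ be the Shimura curve. Thus $X_1=S$. In both cases there are Hecke operators $T_q$, Atkin--Lehner involutions $w_\ell$, and CM points with an action of $G_K$. For even $\fn$, a CM point is a class of optimal embeddings, and has an image in $X_\fn$. We only use CM points of conductor dividing $cp^\infty$.

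Let $\fn$ be even, and let $\ell\neq\ell'$ be auxiliary primes not dividing $\fn$. Let $J$ be the Jacobian of $X_{\fn\ell}$. We recall two geometric facts; see \cite[\S4]{Ri90}, \cite[\S\S5, 8, 9]{BD} and \cite[\S1]{Ne12}. Both are compatible with the Hecke operators and involutions at the other primes.
\begin{enumerate}
\item[(G1)] Over $K_\ell$, the curve $X_{\fn\ell}$ has a \v Cerednik--Drinfeld uniformization, and $J$ has split toric reduction. The dual graph has vertex set $X_\fn\times\Z/2$ and edge lengths prime to $p$. Frobenius acts on it as $w_\ell$, which sends $(y,i)$ to $(y,i+1)$. The $p$-part of the component group is the quotient of $\Z_p[X_\fn\times\Z/2]^0$ by the elements $(\ell+1)(y,i)-(T_\ell y,i+1)$. For each CM point $P$ of $X_\fn$, there is a CM point $P'$ of $X_{\fn\ell}$ of the same conductor such that every $\sigma P'$ reduces to a smooth point of the component $(\sigma P,0)$.
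\item[(G2)] The supersingular points of $X_{\fn\ell}$ modulo $\ell'$ are rational over $\F_{\ell'^2}$ and form the set $X_{\fn\ell\ell'}$. Frobenius acts on them as $w_{\ell'}$. For each $P'$, there is a CM point $P''$ of $X_{\fn\ell\ell'}$ of the same conductor such that every $\sigma P'$ reduces to $\sigma P''$.
\end{enumerate}

Fix $n\geq1$ such that $\xi\bmod\varpi^k$ factors through $\Gal(K[cp^n]/K)$. A \emph{special value} of even level $\fn$ is an element
$$\nu=\sum_{\sigma\in\Gal(K[cp^n]/K)}\xi(\sigma)\varphi(\sigma Z)\in R .$$
Here $Z$ is an $\cO$-linear combination of CM points of conductor dividing $cp^n$. The function $\varphi:X_\fn\to R$ must satisfy $\varphi\circ T_q=a_q\varphi$ for $q\nmid N\fn$, and $\varphi\circ w_q=\epsilon_q\varphi$ for $q\mid\fn$. We allow $\varphi$ to be divisible by $\varpi$. For example, $\eta\Theta(x)$ is a special value of level $1$.

\begin{lem}\label{lem:recip}
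Let $\nu$ be a special value of level $\fn$, and let $\ell\nmid\fn$ be auxiliary. There is $z\in\Sel_{\fn\ell}$ with $\partial_\ell z\sim\varpi^C\nu$, such that $\fin_{\ell'}z$ is a special value of level $\fn\ell\ell'$ for every auxiliary $\ell'\nmid\fn\ell$.
\end{lem}
\begin{proof}
Write $\epsilon=\epsilon_\ell$. Let $\mathcal X$ be the character group of $J$ at $\ell$, tensored with $\Z_p$. There is an exact sequence $0\to\mathcal X^*(1)\to T_pJ\to\mathcal X\to0$. By (G1), the function $(y,i)\mapsto\epsilon^i\varphi(y)$ induces a map on the component group $\mathcal X^*/\mathcal X$, hence a map $\omega:\mathcal X^*(1)\to R$. The operator $F_\ell-w_\ell$ sends $T_pJ$ into $\mathcal X^*(1)$. Put $\tilde\omega=\omega\circ(F_\ell-w_\ell)$. Then $\tilde\omega\circ F_\ell=-\epsilon\tilde\omega$, and $\tilde\omega=-2\epsilon\omega$ on $\mathcal X^*(1)$. Moreover, $\tilde\omega$ factors through the largest quotient $\mathcal M$ of $T_pJ\otimes R$ on which $T_q=a_q$ for $q\nmid N\fn\ell$ and $w_q=\epsilon_q$ for $q\mid\fn\ell$.

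We turn $\tilde\omega$ into a Galois equivariant map by the argument of \cite{BLR}. Let $*$ be the anti-involution of $\cO[G_\Q]$ given by $g^*=\det\rho(g)g^{-1}$. By the Eichler--Shimura relation and Chebotarev's theorem, $y+y^*=\mathrm{tr}\,\rho(y)$ on $\mathcal M$ for all $y\in\cO[G_\Q]$. Suppose $\rho(t)=0$. Applying this identity to $t$ and $ty$ gives $ty=y^*t$ on $\mathcal M$. Expanding $tyy'$ in two ways, we find $st=0$ for every commutator $s$. Also $s^*s=\det\rho(s)$ on $\mathcal M$. Taking $s=[y_{+-},y_{-+}]$, we see that $\varpi^{4C_0}t$ kills $\mathcal M$. By (B1), the same holds whenever $\rho(t)\equiv0\pmod{\varpi^{k+C_0}}$.

Let $i=-\epsilon$, and define
$$\pi:\mathcal M\to T/\varpi^k,\qquad\pi(m)=\varpi^{4C_0}\sum_j\tilde\omega(y_{ij}m)e_j .$$
Taking $t=y_{ij}g-\sum_{j'}\rho(g)_{jj'}y_{ij'}$ shows that $\pi$ is $G_\Q$-equivariant. Taking $t=y_{ii}-\varpi^{C_0}(1-\epsilon F_\ell)/2$ shows that its $e_i$-coordinate is $\varpi^{5C_0}\tilde\omega$.

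Lift $Z$ to $Z'$ by (G1). The divisor $(T_p-p-1)Z'$ defines an element of $J(K[cp^n])\otimes\cO$. Apply the Kummer map, then $\pi$, then corestriction twisted by $\xi$. This gives $z_0\in H^1(K,M)$, unramified outside $Npc\fn\ell$. We check the other local conditions.
\begin{itemize}
\item A prime $q\mid\fn\ell$ splits completely in $K[cp^n]/K$. By the uniformization of $J$, Kummer classes at $q$ come from the toric part of $T_pJ$. There $F_q$ acts by $qw_q$, so $\pi$ maps the toric part into $Re_{-\epsilon_q}$. Thus $z_0\in H^1_{\mathrm{ord}}$ at $q$.
\item At $p$, the variety $J$ has good reduction. By Raynaud's theorem over $\Z_p$, the map $J[p^k]\to T^-/\varpi^k$ extends to a map to an \'etale group scheme. It therefore sends Kummer classes to unramified classes, and (B4) applies.
\item At $v\mid Nc$, (B3) applies.
\end{itemize}
So a fixed multiple $z=\varpi^Cz_0$ lies in $\Sel_{\fn\ell}$.

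On a generator of tame inertia at $\ell$, the Kummer cocycle of a point of $J(K_\ell)$ gives an element of $\mathcal X^*(1)$ which lifts the component of that point. By (G1), $\partial_\ell z_0\sim\varpi^{5C_0}(a_p-p-1)\nu$.

Finally, for $y\in X_{\fn\ell\ell'}$, apply the Kummer map, $\pi$ and $\fin_{\ell'}$ to $(T_p-p-1)y\in J(\F_{\ell'^2})$. Call the result $\varphi'(y)$. The function $\varphi'$ inherits its eigenvalues from $\mathcal M$, and $\varphi'\circ w_{\ell'}=\epsilon_{\ell'}\varphi'$ because $w_{\ell'}$ acts as Frobenius. By (G2), $\fin_{\ell'}z_0=\sum\xi(\sigma)\varphi'(\sigma Z'')$, where $Z''$ is the reduction of $Z'$.
\end{proof}

\subsection{The descent}

\begin{lem}\label{lem:step}
Let $\nu$ be a special value of level $\fn$ and valuation $e$, with $k>3(e+C)$. Let $\varpi^d$ be the exponent of $\Sel_\fn$. There are an integer $a\geq\max(0,d-C)$ and a special value of some level $\fn\ell\ell'$, of valuation $e'$, such that
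$$e'\leq e-a+C,\qquad|\lg\Sel_{\fn\ell\ell'}-\lg\Sel_\fn+2a|\leq C .$$
\end{lem}
\begin{proof}
By Lemma \ref{lem:cheb}, choose $\ell$ with $a=\lg\fin_\ell(\Sel_\fn)\geq d-C$. Then $\partial_\ell(\Sel_{\fn\ell})=\varpi^aR$ by Lemma \ref{lem:parity}. Let $z$ be given by Lemma \ref{lem:recip}. Its existence shows that $a$ and $d$ are at most $e+C$. Choose $z_1\in\Sel_{\fn\ell}$ with $\partial_\ell z_1=\varpi^a$. Then $z=\beta z_1+z_2$, with $\ord\beta\leq e-a+C$ and $z_2\in\Sel_\fn$.

Let $\varpi^i$ be the order of $z_1$, so that $i\geq k-a\geq d$. By Lemma \ref{lem:lift}, both $\varpi^Cz_1$ and $\varpi^C\Sel_\fn$ come from Selmer groups of $M_i$. Lemma \ref{lem:parity} for $M_i$ gives $(a-C)+(k-a-C)\leq i$. So $k-i$ is bounded.

By Lemma \ref{lem:cheb}, we can now choose $\ell'$ with $\ord\fin_{\ell'}z_1\leq C$. As $\fin_{\ell'}z_2\in\varpi^{k-d}R$, the special value $\fin_{\ell'}z$ has valuation at most $e-a+C$. Put $b=\lg\fin_{\ell'}(\Sel_{\fn\ell})$, so that $k-C\leq b\leq k$. Two applications of Lemma \ref{lem:parity} give
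$$\lg\Sel_{\fn\ell\ell'}=\lg\Sel_\fn+(k-2a)+(k-2b),$$
which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ES}]
The module $M_1$ does not depend on $x$. So $\Sel_1$ is generated by at most $r$ elements, for a constant $r\geq3$. By Lemma \ref{lem:parity}, each auxiliary prime adds at most one generator. Choose $j_0$ with $\prod_{0\le j<j_0}(1-2/(r+2j))<\varepsilon$, and then take $k$ very large.

Apply Lemma \ref{lem:step} $j_0$ times, starting from $\eta\Theta(x)$. Let $s_j$ be the successive lengths of the Selmer groups, and $e_j\geq0$ the valuations of the special values. At step $j$ we have $d\geq s_j/(r+2j)$. Hence
$$s_{j+1}\leq\Big(1-\frac2{r+2j}\Big)s_j+C,\qquad s_j-2e_j\leq s_{j+1}-2e_{j+1}+C .$$
It follows that $s_0-2e_0\leq s_{j_0}+Cj_0\leq\varepsilon s_0+2Cj_0$.

It remains to compare $s_0$ with $\chi(\cC_x)$. The complex $\cC_x$ has cohomology in degrees $1,2,3$. So for large $k$,
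$$\chi(\cC_x)\leq\lg H^2(\cC_x)\leq\lg H^1(\cC_x\otimes^LR).$$
By (B3) and (B4), the map from the last group to $H^1(K,M)$ has kernel of bounded length, and its image has length at most $s_0+C$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

We first obtain the anticyclotomic main conjecture in our setting.

\begin{thm}\label{thm:MC}
The complex $\cC$ is torsion, and its characteristic element $\mathcal A$ is $\theta^2$ times a unit of $\Lambda$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:residual}, $\cC$ is acyclic at the prime $(\varpi)$. Moreover $\theta^2/\mathcal A$ is a unit at this prime, and its reduction has $X$-adic valuation $0$. By Weierstrass preparation, it is a unit times $g_1/g_2$, for coprime distinguished polynomials $g_1,g_2$ of the same degree.

Suppose $g_2$ has a root $x_0$, which we may take in $\cO$. The orders of vanishing $d_1$ of $\mathcal A$ and $d_2$ of $\theta^2$ at $x_0$ then satisfy $d_1>d_2$. Apply Proposition \ref{prop:ES} at $x=x_0+\varpi^j$ and let $j\to\infty$. This gives $(1-\varepsilon)d_1\leq d_2$ for every $\varepsilon$, a contradiction. So $g_1=g_2=1$.
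\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The complex $\cC_0$ differs from $\cC(\psi)$ by the finite groups $H^1(K_v,T_\psi)$ for $v\in Q\cup\{\fN\}$. By Lemma \ref{lem:euler}, it is torsion exactly when $\Sel(K,W_\psi)$ is finite. After inverting $p$, its cohomology lies in degrees $1$ and $2$. So the localization of $\cC$ at $(X)$ is represented by a square matrix, and $\cC_0$ is torsion exactly when $\mathcal A(0)\neq0$. By Theorem \ref{thm:MC}, Lemma \ref{lem:interp} and Proposition \ref{prop:gross}, this means $L(f/K,\psi,1)\neq0$.

Suppose this holds, and put $\mathcal E=2\sum_{v\mid p}\ord(1-\psi(v)\alpha_v^{-1})$. Since $\psi(\bar v)=\psi(v)^{-1}$ in the unramified case, we have $\mathcal E=\sum_{v\mid p}(e_v-t_v)$. Lemmas \ref{lem:euler} and \ref{lem:local} give
$$\chi(\cC_0)=\BSD(\psi)-\ord\eta-2\sum_{q\in Q}m_q+\mathcal E .$$
On the other hand, Theorem \ref{thm:MC} and Lemma \ref{lem:interp} give
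$$\chi(\cC_0)=2\ord\theta(0)=2\ord\Theta_\psi-2\sum_{q\in Q}m_q+\mathcal E .$$
So $\BSD(\psi)=\ord(\eta\Theta_\psi^2)$, and we conclude by Proposition \ref{prop:gross}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fields}]
Apply Theorem \ref{thm:main} to the characters $\psi$ of $\Gal(H/K)$. The conductor-discriminant formula gives $|D_H|=\prod_\psi c(\psi)^2|D_K|$. By Lemma \ref{lem:euler}, we have $\sum_\psi\BSD(\psi)=\BSD(\cO[\Gal(H/K)])$. By Shapiro's lemma and Lemma \ref{lem:local}, this is the stated right-hand side.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quad}]
We first recall the untwisted case, which is Mazur's. By (M3), $\ord(L(f,1)/\Omega_f^+)=-\ord\eta$. The group $H^0(\Q,W)$ is killed by $\eta$, by (M1) and the Eichler--Shimura relation. So it is isomorphic to $\cO/\eta$, by (M2).

We also have $\Sel(\Q,W)=0$. Indeed, consider the preimage of $\Sel(\Q,W)$ in $H^1(\Q,\F)\oplus H^1(\Q,\F(1))$. Its classes are flat at $p$ and unramified outside $Np$. If the first component of such a class vanishes, the second lies in $\Z[1/N]^\times\otimes\F$. It is trivial at $N$ by the proof of Lemma \ref{lem:local}(2), so it is zero. The first components lie in the line of characters unramified outside $N$. So the preimage has dimension at most one, and it equals its subspace $H^0(\Q,W)/\varpi$. Hence $\Sel(\Q,W)[\varpi]=0$.

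For $D\neq1$ we have $H^0(\Q,W_{\chi_D})=0$. If $D<0$, apply Theorem \ref{thm:main} to $K=\Q(\sqrt D)$ and $\psi=1$, and subtract the untwisted terms.

If $D>0$, choose a fundamental discriminant $D'<0$ prime to $D$, with $\chi_{D'}(N)=-1$ and $L(f,\chi_{D'},1)\neq0$. It exists by \cite[Theorem B]{FH}. Then $N$ is inert in $K=\Q(\sqrt{DD'})$, and $\chi_D\oplus\chi_{D'}$ is induced from an unramified genus character $\psi$ of $K$. Apply Theorem \ref{thm:main} to $\psi$, and subtract the formula for $D'$.
\end{proof}

\end{document}
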